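\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\pts}{\mathcal P}
\newcommand{\lines}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\operatorname{ex}}

\begin{document}

\title{A sum-product exponent above $1.34$ for real numbers and quaternions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite set $A$ of quaternions satisfies
\[ \max\{|A+A|,|AA|\}\gg_\eps |A|^{4/3+32/3801-\eps}. \]
The exponent $1.3417\ldots$ also exceeds the best one previously known for real numbers and integers, which is $4/3+1/303=1.3366\ldots$.
\end{abstract}

\section{Introduction}

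We write $X\ll Y$ or $Y\gg X$ if $X\le CY$ for an absolute constant $C$, and a subscript records a parameter on which $C$ may depend. Throughout, $n$ is a large parameter, which will be the size of the set under study, and all finite sets have at most $n^{10}$ elements. We write $X\lesssim Y$ or $Y\gtrsim X$ if $X\ll_\eps n^\eps Y$ for every $\eps>0$. This notation absorbs the logarithms lost in dyadic pigeonholing.

The sum-product problem asks how small the sets
\[ A+A=\{a+b:a,b\in A\}\quad\text{and}\quad AA=\{ab:a,b\in A\} \]
can be at the same time. It goes back to the following conjecture~\cite{es83}.

\begin{conjecture}[Erd\H{o}s, Szemer\'edi]
For every $\delta<1$, all finite sets $A$ of integers satisfy $\max\{|A+A|,|AA|\}\gg_\delta|A|^{1+\delta}$.
\end{conjecture}

The best lower bounds for integers have been proved for all real sets. Elekes~\cite{elekes97} obtained the exponent $5/4$, Solymosi~\cite{solymosi09} obtained $4/3-\eps$, and Konyagin and Shkredov~\cite{ks15,ks16} reached $4/3+c$ for a small $c>0$. Later work showed that $c$ can be anything below $5/5277$ (Shakan~\cite{shakan19}), $2/1167$ (Rudnev and Stevens~\cite{rs22}), $2/951$ (Bloom~\cite{bloom25}), $10/4407$ (Cushman~\cite{cushman25}), and most recently $1/303$ (Zhang, Wang and Zeng~\cite{zwz26}). In the other direction, Bloom, Sawin, Schildkraut and Zhelezov~\cite{bssz26} disproved the analogue of the conjecture for real numbers. Zhang, Zeng and Wang~\cite{zzw26} give arbitrarily large real sets with $\max\{|A+A|,|AA|\}\le|A|^{1.95835}$.

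Solymosi's bound was extended to $\CC$ by Konyagin and Rudnev~\cite{kr13}, and to the quaternions $\HH$ by Solymosi and Wong~\cite{sw17}. Basit and Lund~\cite{bl19} then proved the exponent $4/3+c$ for $\HH$, with a small unspecified $c>0$. To our knowledge this has remained the best result for quaternions. We improve all of these lower bounds.

\begin{theorem}\label{th:main}
For every $\eps>0$ and every finite set $A\subset\HH$,
\[ \max\{|A+A|,|AA|\}\gg_\eps|A|^{\frac{1700}{1267}-\eps}. \]
\end{theorem}

Here $1700/1267=4/3+32/3801>4/3+1/119$. The theorem applies in particular to integers, real numbers and complex numbers. It does not determine the optimal exponent, which for $\RR$, $\CC$ and $\HH$ now lies between $1.3417$ and $1.95835$.

\paragraph{Overview}
Suppose that $|A|=n$ and that $A+A$ and $AA$ both have about $n^{4/3}$ elements. In the model case there is a set $S$ of about $n^{4/3}$ ratios $\lambda$ whose fibers $A\cap A\lambda^{-1}$ have about $n^{2/3}$ elements. Konyagin and Shkredov observed that Solymosi's argument is then nearly tight. This forces many solutions of a linear equation $a_1\alpha+a_2\beta=a_3$ with variables in three fibers. By an argument of Elekes and Ruzsa~\cite{er03}, the fibers then have small multiplicative energy. Section~\ref{sec:energies} proves a sharper form of this statement, valid in $\HH$.

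Earlier proofs go on to apply a sumset estimate based on higher energies. We instead use the linear equation a second time (Section~\ref{sec:planar}). In the commutative case, the ratio $s=a_1/a_2$ takes about $n^{4/3}$ values on its solutions. On the other hand, $S/S$ is not much larger than $S$, so $s$ and $\alpha s+\beta$ both behave like elements of a multiplicative group of size $n^{4/3}$. The Szemer\'edi--Trotter theorem allows only about $n^{8/9}$ such values.

The passage to ratios is modeled on Shkredov's proof that difference sets are not multiplicatively closed~\cite{shkredov16}, and the incidence count on the work of Garaev and Shen~\cite{gs10}. The bound for $S/S$ is a two-sided Katz--Koester inclusion~\cite{kk10}, suggested by the fibring inequality of~\cite{ggmt25}. Finally, Section~\ref{sec:nonplanar} obtains a better bound for quaternion sets that are not essentially commutative.

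\section{Preliminaries}\label{sec:prelims}

Let $\HH^*=\HH\setminus\{0\}$. For a finite set $B\subset\HH^*$, put
\[ r_B(\xi)=|B\cap B\xi^{-1}|=|\{(b,b')\in B^2:b^{-1}b'=\xi\}|,\qquad E(B)=\sum_\xi r_B(\xi)^2. \]
We call $E(B)$ the {\em (multiplicative) energy} of $B$. The equation $b_1^{-1}b_2=b_3^{-1}b_4$ is equivalent to $b_3b_1^{-1}=b_4b_2^{-1}$, so right quotients give the same energy. In particular $E(Bc)=E(B)$ for $c\ne0$. Using this equivalence and the Cauchy--Schwarz inequality, we have
\begin{equation}\label{eq:cs}
|\{(b_1,\dots,b_4)\in B_1\times\dots\times B_4:b_1^{-1}b_2=b_3^{-1}b_4\}|\le\prod_{i=1}^4E(B_i)^{1/4}.
\end{equation}
Expanding $E(B_1\cup B_2)$ into sixteen such counts gives
\begin{equation}\label{eq:triangle}
E(B_1\cup B_2)^{1/4}\le E(B_1)^{1/4}+E(B_2)^{1/4}.
\end{equation}
Since $b_1b_2=b_1'b_2'$ is equivalent to $b_1'^{-1}b_1=b_2'b_2^{-1}$, Cauchy--Schwarz also gives
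\begin{equation}\label{eq:product}
|B_1B_2|\ge\frac{|B_1|^2|B_2|^2}{E(B_1)^{1/2}E(B_2)^{1/2}}.
\end{equation}

\subsection{Results from incidence geometry}

A {\em line} of {\em slope} $\xi$ is a set $\{(x,x\xi+c):x\in\HH\}$, where $\xi,c\in\HH$. Two distinct points lie on at most one line. The only external result we need is the following special case of a theorem of Solymosi and Tao~\cite{st12} (see also~\cite[Theorem 2.1]{bl19}).

\begin{theorem}\label{th:st}
For every $\eps>0$ there is a constant $C_\eps$ such that the number of incidences between a finite set $\pts\subset\HH^2$ and a finite set $\lines$ of lines is at most
\[ C_\eps|\pts|^{2/3+\eps}|\lines|^{2/3}+\tfrac32|\pts|+\tfrac32|\lines|. \]
\end{theorem}

It follows that, for $j\ge2$, the number of lines containing at least $j$ points of $\pts$ is $\lesssim|\pts|^2/j^3+|\pts|/j$. Also, if the lines carry integer weights $1\le\omega(\ell)\le n^2$, then applying the theorem to each dyadic range of weights gives
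\begin{equation}\label{eq:weighted}
\sum_\ell\omega(\ell)|\ell\cap\pts|\lesssim|\pts|^{2/3}\Big(\sum_\ell\omega(\ell)^{3/2}\Big)^{2/3}+n^2|\pts|+\sum_\ell\omega(\ell).
\end{equation}

\subsection{Pencils}

A {\em pencil} is a finite set of the form
\[ P=\bigcup_{\lambda\in S}P_\lambda,\qquad P_\lambda=\{(b,b\lambda):b\in B_\lambda\}, \]
where $S\subset\HH$ is the set of {\em slopes}, and the {\em fibers} $B_\lambda\subset\HH^*$ all have the same size $\tau\ge1$, called the {\em height}. The {\em excess} of $P$ is
\[ \ex(P)=\frac{|P+P|}{|S|\tau^2}. \]
For $\nu\in S$, the additive map $\pi_\nu(x,y)=y-x\nu$ vanishes on $P_\nu$, and maps $P_\lambda$ bijectively onto $B_\lambda(\lambda-\nu)$ when $\lambda\ne\nu$. In particular $|P_\lambda+P_\nu|=\tau^2$ for $\lambda\neq\nu$.

Let $\theta=\pi/16$. A {\em narrow cone} is a closed circular cone of half-angle $\theta$ in $\HH=\RR^4$. Its apex is $0$ unless stated otherwise. For any apex $z$, we can cover $\HH$ by $O(1)$ narrow cones. If $x,y$ lie in a narrow cone with apex $z$, then
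\begin{equation}\label{eq:cone}
0<|y-z|\le|x-z|\quad\Longrightarrow\quad|x-y|<|x-z|.
\end{equation}

For positive reals, the next lemma follows by grouping consecutive slopes, as in~\cite{ks15}. The counting with cones is similar to that in~\cite{sw17,bl19}.

\begin{lemma}\label{le:bunch}
There is an absolute constant $C$ with the following property. Let $L\ge2$ be an integer, and let $P$ be a pencil of height $\tau$ with at least $CL\log n$ slopes. Then $P$ contains a pencil with exactly $L$ slopes, height $\gg\tau$, and excess $\ll\ex(P)\log n$.
\end{lemma}

\begin{proof}
After reducing the height and the number of slopes by constant factors, we may assume that all fibers lie in a single narrow cone. Let $h=\lceil C_1L\log n\rceil$, where $C_1$ is a large constant. We take $C$ large enough that $h\le|S|$.

For each $\lambda\in S$, choose $h$ points of $S$ nearest to $\lambda$, breaking ties arbitrarily. The greedy algorithm gives a set $R\subset S$ that meets each of these $h$-element sets, with
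\[ |R|\le1+(|S|/h)\ln|S|\ll|S|/(C_1L). \]
For $\lambda\in S\setminus R$, let $o(\lambda)$ be a nearest point of $R$, and let $\mathcal D_\lambda$ be the open ball with center $\lambda$ and radius $|\lambda-o(\lambda)|$. This ball contains fewer than $h$ points of $S$.

Each $z\in\HH$ lies in $O(h)$ of the balls. Indeed, consider the centers, in one narrow cone with apex $z$, of the balls that contain $z$. By~\eqref{eq:cone}, they all lie in the ball of the one farthest from $z$.

Divide $S\setminus R$ into $O(|R|)$ groups, so that within each group $o=o(\lambda)$ is constant and the vectors $\lambda-o$ lie in one narrow cone. Order each group by increasing distance from $o$ and cut it into consecutive blocks of size $L$, the last of which may be incomplete. Call a block a {\em bunch} if it is followed by a complete block. At most $2L$ points of each group lie outside the bunches. Hence, for $C_1$ large, there are at least $|S|/(2L)$ bunches.

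Let $\Lambda$ be a bunch, and let $P_\Lambda=\bigcup_{\lambda\in\Lambda}P_\lambda$. We claim that if $(x,y)\in P_\Lambda+P_\Lambda$, then $z=x^{-1}y$ lies in $\mathcal D_\mu$ for every $\mu$ in the next block. Put $e=\mu-o$, and write
\[ z-o=(a+a')^{-1}\big(a(\lambda-o)+a'(\lambda'-o)\big), \]
with $\lambda,\lambda'\in\Lambda$, $a\in B_\lambda$ and $a'\in B_{\lambda'}$. Multiplication on either side by a nonzero quaternion preserves angles. So $a(\lambda-o)$ and $a'(\lambda'-o)$ each make an angle of at most $4\theta$ with $(a+a')e$. Therefore $z-o$ is nonzero and makes an angle of at most $4\theta$ with $e$. Moreover,
\[ |z-o|\le\frac{|a|+|a'|}{|a+a'|}|e|\le\frac{|e|}{\cos\theta}<2|e|\cos4\theta. \]
The law of cosines now gives $|z-\mu|<|e|$, as claimed.

Thus each point of $P+P$ lies in $P_\Lambda+P_\Lambda$ for $O(h/L)=O(\log n)$ bunches $\Lambda$. By averaging, some bunch satisfies $|P_\Lambda+P_\Lambda|\ll L|P+P|(\log n)/|S|$.
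\end{proof}

A pencil with two slopes has excess at least $1/2$. We therefore recover Solymosi's inequality.

\begin{corollary}\label{co:solymosi}
Every pencil with at least two slopes has excess $\gtrsim1$.
\end{corollary}

\begin{proof}
If $|S|\ge2C\log n$, apply Lemma~\ref{le:bunch} with $L=2$. Otherwise use $\ex(P)\ge1/|S|$.
\end{proof}

\section{Bounding energies}\label{sec:energies}

We now show that most fibers of a pencil with small excess contain a large subset of small energy. The starting point is an estimate of Elekes--Ruzsa type. A version for real numbers appears in~\cite{rs22}.

\begin{lemma}\label{le:er}
Let $U,V\subset\HH$ and $B\subset\HH^*$ be finite. Suppose that every element of $B$ has at least $k\ge1$ representations $u+v$ with $u\in U$ and $v\in V$. Then
\[ E(B)\lesssim|U|^3|V|^3/k^4. \]
\end{lemma}

\begin{proof}
Assume that $|U|\le|V|$, and let $X=(-U)\times(-U)$ and $Z=V\times V$. For $p\in X$ and a line $\ell$ through $p$, let $j(p,\ell)\le|V|$ be the number of points of $Z\setminus\{p\}$ on $\ell$. For each $\xi$, there are at least $k^2r_B(\xi)$ pairs $(p,q)\in X\times Z$ with $q-p=(b,b\xi)$ and $b,b\xi\in B$. Each such pair lies on a line of slope $\xi$. Applying Cauchy--Schwarz in $p$ and summing over $\xi$, we get
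\[ k^4E(B)\le|U|^2\sum_{(p,\ell)}j(p,\ell)^2. \]

Let $I_j$ be the number of pairs $(p,\ell)$ with $j\le j(p,\ell)<2j$. It suffices to show that $j^2I_j\lesssim|U||V|^3$ for all $1\le j\le|V|$. If $j\le2|V|/|U|$, this follows from the trivial bound $jI_j\le|U|^2|V|^2$. Otherwise $j\ge2$, and $\lesssim|V|^4/j^3$ lines contain at least $j$ points of $Z$. Applying Theorem~\ref{th:st} to these lines and $X$ gives
\[ j^2I_j\lesssim|U|^{4/3}|V|^{8/3}+j^2|U|^2+|V|^4/j\ll|U||V|^3. \qedhere \]
\end{proof}

Call a finite set $W\subset\HH^*$ {\em $\sigma$-rich} if $E(B)^{1/4}\ge\sigma|B|$ for every $B\subset W$. This property passes to subsets of $W$, and to the dilates $Wc$ with $c\neq0$.

\begin{lemma}\label{le:rich}
\begin{enumerate}
\item[(a)] If $W$ is $\sigma$-rich and $U,V\subset\HH$ are finite, then
\[ |\{(u,v)\in U\times V:u+v\in W\}|\lesssim\sigma^{-1}(|U||V|)^{3/4}. \]
\item[(b)] Let $W_1,\dots,W_l$ be $\sigma$-rich, with $l\le L$. The set of points that belong to at least $m\geq1$ and fewer than $2m$ of these sets is $\frac12\sigma(m/L)^{3/4}$-rich.
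\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $B$ be the set of elements of $W$ with at least $k$ and fewer than $2k$ representations. Lemma~\ref{le:er} gives $\sigma k|B|\lesssim(|U||V|)^{3/4}$. Now sum over dyadic $k$.

For (b), let $B$ be a subset of the set in question. We have $r_{B\cap W_i}\le r_B$ and $\sum_ir_{B\cap W_i}\le2mr_B$. Also $\sum_i|B\cap W_i|\ge m|B|$. By H\"older's inequality,
\[ 2mE(B)\ge\sum_iE(B\cap W_i)\ge\sigma^4\sum_i|B\cap W_i|^4\ge\sigma^4m^4|B|^4/L^3. \qedhere \]
\end{proof}

The next lemma says that rich fibers force a large excess. To count coincidences $p_1+p_2=p_3+p_4$, we project along the slope of $p_4$ and treat all the other slopes at once. The main difficulty is that this projection need not be injective.

\begin{lemma}\label{le:richpencil}
Fix $\delta>0$, and let $n$ be large in terms of $\delta$. Let $P$ be a pencil with $L\ge2$ slopes and height $\tau$. If all fibers are $\sigma$-rich, where
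\[ \sigma\ge n^\delta L^{47/44}\tau^{-1/2}, \]
then $\ex(P)\gtrsim L^{8/11}$.
\end{lemma}

\begin{proof}
Fix a slope $\nu$, and let $\widehat P_\nu=P\setminus P_\nu$. For each power of two $m\le L$, let $W_m$ be the set of values that $\pi_\nu$ takes at least $m$ and fewer than $2m$ times on $\widehat P_\nu$. Let $\Omega_m\subset\widehat P_\nu$ be the preimage of $W_m$, and write $|\Omega_m|=\eta_mL\tau$. Then $\eta_m\le1$ for all $m$, and $\eta_m\gtrsim1$ for some $m$. Put
\[ \Psi=\max_m\eta_m^3m\gtrsim1. \]

If this maximum is attained at some $m$ with $\eta_m\ge L^{-3/11}$, select such an $m$. Otherwise $\Psi\le L^{2/11}$, and we select an $m$ for which $\eta_m$ is largest. In either case, $\eta=\eta_m$ satisfies
\begin{equation}\label{eq:selection}
\eta\gtrsim L^{-3/11}\qquad\text{and}\qquad\Psi^{1/2}m^{-3/4}\lesssim\eta^2L^{1/11}.
\end{equation}
In the second case this is clear. In the first case, $\Psi^{1/2}m^{-3/4}\eta^{-2}=(\eta^2m)^{-1/4}\le\Psi^{-1/4}\lesssim1$.

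Let $\Sigma_\nu$ be the set of points of $\Omega_m+P_\nu$ that have exactly one representation $p+q$ with $p\in\widehat P_\nu$ and $q\in P_\nu$. We first show that
\begin{equation}\label{eq:size}
\tfrac12\eta L\tau^2\le|\Sigma_\nu|\le\eta L\tau^2.
\end{equation}
Suppose that $(p,q)\in\Omega_m\times P_\nu$, with $p\in P_\kappa$, and that $p'+q'$ is a second representation of $p+q$, with $p'\in P_{\kappa'}$. Then $\kappa'\notin\{\kappa,\nu\}$, and
\[ \pi_{\kappa'}(p)+\pi_{\kappa'}(q)\in\pi_{\kappa'}(P_\nu). \]
The set on the right is $\sigma$-rich. By Lemma~\ref{le:rich}(a), H\"older's inequality and~\eqref{eq:selection}, the number of such pairs $(p,q)$ is
\[ \lesssim\sum_{\kappa,\kappa'}\sigma^{-1}\big(\tau|\Omega_m\cap P_\kappa|\big)^{3/4}\le\sigma^{-1}\eta^{3/4}L^2\tau^{3/2}\lesssim n^{-\delta}\eta L\tau^2. \]
This proves~\eqref{eq:size}.

Next, let $\Theta_\nu$ be the number of pairs $(p_1,p_2)\in\widehat P_\nu\times\widehat P_\nu$ with $p_1+p_2\in\Sigma_\nu$. Any such pair satisfies $\pi_\nu(p_1)+\pi_\nu(p_2)\in W_m$. By Lemma~\ref{le:rich}(b), the set $W_m$ is $\frac12\sigma(m/L)^{3/4}$-rich. Also, for every $m'$ we have $|W_{m'}|\le\eta_{m'}L\tau/m'$, and so $m'|W_{m'}|^{3/4}\le\Psi^{1/4}(L\tau)^{3/4}$. Lemma~\ref{le:rich}(a) and~\eqref{eq:selection} now give
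\begin{align*}
\Theta_\nu&\lesssim\sum_{m_1,m_2}m_1m_2\,\sigma^{-1}(L/m)^{3/4}\big(|W_{m_1}||W_{m_2}|\big)^{3/4}\\
&\lesssim\sigma^{-1}L^{9/4}\tau^{3/2}\Psi^{1/2}m^{-3/4}\lesssim\eta^2L^{14/11}\tau^2.
\end{align*}

Now let $\nu$ vary, and write $\eta(\nu)$ for the selected value of $\eta$. Each pair $(z,\nu')$ with $z\in\Sigma_\nu\cap\Sigma_{\nu'}$ gives a different ordered pair $(p_1,p_2)\in\widehat P_{\nu'}\times P_{\nu'}$ with sum $z$. By the definition of $\Sigma_\nu$, at most $2|\Sigma_\nu|$ of these ordered pairs have a member in $P_\nu$. Hence
\[ \sum_{\nu'}|\Sigma_\nu\cap\Sigma_{\nu'}|\le2|\Sigma_\nu|+\Theta_\nu\lesssim\eta(\nu)^2L^{14/11}\tau^2. \]
The function $f=\sum_\nu\eta(\nu)^{-1}1_{\Sigma_\nu}$ is supported on $P+P$, and $\sum_zf(z)\ge L^2\tau^2/2$ by~\eqref{eq:size}. By the inequality of arithmetic and geometric means,
\[ \sum_zf(z)^2\le\sum_\nu\eta(\nu)^{-2}\sum_{\nu'}|\Sigma_\nu\cap\Sigma_{\nu'}|\lesssim L^{25/11}\tau^2. \]
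Cauchy--Schwarz gives $|P+P|\gtrsim L^{19/11}\tau^2$, as required.
\end{proof}

We can now prove the main result of this section. The corresponding estimate of Rudnev and Stevens~\cite{rs22} has $8$ in place of $47/8$. The proof splits each fiber according to energy, in the spirit of Balog and Wooley~\cite{bw17}.

\begin{theorem}\label{th:fibers}
Let $P$ be a pencil of height $\tau$, with at least $n^{1/2}$ slopes and with $\ex(P)\le n^{1/4}$. Then at least three quarters of its fibers contain a subset $B$ with
\[ |B|\ge\tau/2\qquad\text{and}\qquad E(B)\lesssim\ex(P)^{47/8}\tau^2. \]
\end{theorem}

\begin{proof}
Fix $0<\delta<1/10$, and put
\[ L=\lceil n^\delta\ex(P)^{11/8}\rceil,\qquad\sigma=n^{2\delta}L^{47/44}\tau^{-1/2}. \]
For large $n$ we have $2\le L\le n^{0.45}$, by Corollary~\ref{co:solymosi}. In each fiber, take a maximal subset $B$, possibly empty, with $E(B)^{1/4}\le\sigma|B|$. By~\eqref{eq:triangle}, the rest of the fiber is $\sigma$-rich.

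Suppose that $|B|<\tau/2$ for more than a quarter of the fibers. The rich parts then contain a pencil of height $\lceil\tau/2\rceil$ and excess at most $16\ex(P)$. By Lemma~\ref{le:bunch}, this contains a pencil with $L$ slopes, height $\gg\tau$, and excess $\lesssim\ex(P)$. But Lemma~\ref{le:richpencil} shows that its excess is $\gtrsim L^{8/11}\ge n^{8\delta/11}\ex(P)$. This is impossible for large $n$.

Thus at least three quarters of the fibers have a subset of size at least $\tau/2$ and energy at most $\sigma^4\tau^4\ll n^{13\delta}\ex(P)^{47/8}\tau^2$. To make the choice independent of $\delta$, take in each fiber a subset of size at least $\tau/2$ with least energy, and keep the three quarters for which this energy is smallest.
\end{proof}

\section{Main Theorem}\label{sec:proof}

Section~\ref{sec:initial} reduces Theorem~\ref{th:main} to two cases and selects a set of popular ratios. The two cases are treated in Sections~\ref{sec:planar} and~\ref{sec:nonplanar}.

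\subsection{Initial setup and pigeonholing}\label{sec:initial}

A {\em plane} is a two-dimensional real linear subspace of $\HH$. The centralizer of a non-real quaternion $g$ is the field $\RR+\RR g\cong\CC$, and {\em subfield} will always mean a field of this form. Every plane can be written as $xF$, and also as $F'x$, with $x\ne0$ and subfields $F,F'$.

We may assume that $0\notin A$. Suppose that a plane $xF$ contains more than half of $A$, and let $A_1=\{a\in F:xa\in A\}$. Then $|A_1+A_1|\le|A+A|$ and $|A_1xA_1|\le|AA|$. Write $x=x_0+x_1$, with $x_0\in F$ and $x_1\perp F$. For $a,b\in F$ we have
\[ axb=x_0ab+x_1\bar ab, \]
where the first term lies in $F$ and the second is orthogonal to $F$. So $|AA|$ is at least $|A_1A_1|$ or at least $|\bar A_1A_1|$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
K\gtrsim n^{433/1267}
\end{equation}
whenever $|A|=|A'|=n$, the sets $A+A$, $A'+A'$ and $AA'$ have at most $Kn$ elements, and one of the following holds.
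\begin{enumerate}
\item[(I)] $A,A'\subset\CC\setminus\{0\}$.
\item[(II)] $A=A'\subset\HH^*$, and no plane contains more than half of $A$.
\end{enumerate}
Since $433/1267=0.34175\ldots$, we may assume that $K\le n^{0.35}$. Put
\[ N=K^3/n\le n^{0.05},\qquad\rho=N^{47/8}. \]

In both cases, Cauchy--Schwarz gives $\sum_\lambda r_A(\lambda)r_{A'}(\lambda)\ge n^3/K$. By dyadic pigeonholing, there are powers of two $\tau,\tau'$ and a set $S_0$ on which $\tau\le r_A<2\tau$ and $\tau'\le r_{A'}<2\tau'$, such that
\begin{equation}\label{eq:level}
|S_0|\tau\tau'\gtrsim\sum_\lambda r_A(\lambda)r_{A'}(\lambda)\ge n^3/K.
\end{equation}
By symmetry we may assume that $\tau\ge\tau'$. In case (II) we have $\tau=\tau'$. From $\tau,\tau'\le n$ and $|S_0|\tau'\le n^2$ we get
\begin{equation}\label{eq:tau}
|S_0|\gtrsim n/K,\qquad\tau\gtrsim n/K.
\end{equation}

The sets $A\times A$ and $A'\times A'$ contain pencils with slope set $S_0$ and heights $\tau$ and $\tau'$. By~\eqref{eq:level}, their excesses are $\lesssim N\tau'/\tau$ and $\lesssim N\tau/\tau'$ respectively. Corollary~\ref{co:solymosi} gives $1\le\tau/\tau'\lesssim N$, so both excesses are $\lesssim N^2\le n^{0.1}$. We can therefore apply Theorem~\ref{th:fibers} to both pencils.

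We obtain a set $S\subset S_0$ with $|S|\ge|S_0|/2$, and for each $\lambda\in S$ we obtain sets $B_\lambda\subset A\cap A\lambda^{-1}$ and $B'_\lambda\subset A'\cap A'\lambda^{-1}$, such that
\begin{equation}\label{eq:good}
\begin{aligned}
|B_\lambda|&\ge\tau/2,&\qquad E(B_\lambda)&\lesssim\rho\,(\tau'/\tau)^{47/8}\tau^2,\\
|B'_\lambda|&\ge\tau'/2,&E(B'_\lambda)&\lesssim\rho\,(\tau/\tau')^{47/8}\tau'^2.
\end{aligned}
\end{equation}

\subsection{The case when $A$ lies in a plane}\label{sec:planar}

Assume (I). We may suppose that $S=S^{-1}$, since the sets $B_\lambda\lambda$ and $B'_\lambda\lambda$ can serve for the ratio $\lambda^{-1}$.

\paragraph{The ratio set of $S$ is small.}
Let $Q=\{\lambda/\mu:\lambda,\mu\in S\}$. For $\lambda,\mu\in S$, \eqref{eq:product} and~\eqref{eq:good} give $|B_\lambda B'_\mu|\gtrsim\tau\tau'/\rho$. If $x\in B_\lambda B'_\mu$, then $x\lambda$ and $x\mu$ both lie in $AA'$, and their ratio is $\lambda/\mu$. So every element of $Q$ is the ratio of $\gtrsim\tau\tau'/\rho$ pairs from $AA'$. Hence
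\begin{equation}\label{eq:Q}
|Q|\lesssim\frac{\rho K^2n^2}{\tau\tau'}\le\frac{\rho K^2n^2}{\tau'^2}.
\end{equation}

\paragraph{A second pencil.}
Call $a,b\in A$ {\em neighbors} if $b/a\in S$. This relation is symmetric. Let
\begin{equation}\label{eq:d}
d=\frac{|S|\tau}{8n}\gtrsim\frac{n^2}{K\tau'}.
\end{equation}
Repeatedly delete elements that have fewer than $d$ remaining neighbors. This removes fewer than $|S|\tau/4$ ordered pairs of neighbors. It leaves a set $A_*\subset A$ in which every element has at least $d$ neighbors. Write $r_*=r_{A_*}$ and $E_*=E(A_*)$. At least half of the $\lambda\in S$ satisfy $r_*(\lambda)\ge\tau/2$, so $E_*\ge|S|\tau^2/8$.

Let $\tau_*=\max\{\tau/2,\,E_*/(2n^2)\}$. Then
\[ \sum_{\lambda:\,r_*(\lambda)\ge\tau_*}r_*(\lambda)^2\ge|S|\tau^2/16\gtrsim n^3/K. \]
Indeed, if $\tau_*=\tau/2$ we have just seen this, and otherwise the sum is at least $E_*/2$. By dyadic pigeonholing, $A_*\times A_*$ contains a pencil with height $\gg\tau_*$, with $\gtrsim n/K$ slopes, and with excess $\lesssim N$.

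Use Theorem~\ref{th:fibers} to pass to fibers of small energy. Then apply Lemma~\ref{le:bunch} with an even $L\lesssim N$, chosen large enough that the resulting excess is at most $L/8$. We obtain a pencil $P\subset A_*\times A_*$ with a set $\Lambda$ of $L$ slopes, height $t\gg\tau_*$, and fibers $D_\lambda$, such that
\[ |P+P|\le L^2t^2/8,\qquad E(D_\lambda)\lesssim\rho t^2. \]
By~\eqref{eq:tau} and the choice of $\tau_*$,
\begin{equation}\label{eq:t}
t\gg\tau',\qquad t\gtrsim n/K,\qquad E_*\ll n^2t.
\end{equation}

\paragraph{Many ratios satisfy one linear relation.}
Split $\Lambda$ into two halves, and consider the $L^2/4$ sets $P_\lambda+P_\mu$ with one slope from each half. Each has $t^2$ elements, and their union has at most $L^2t^2/8$. So one of them, say $P_{\lambda_1}+P_{\lambda_2}$, has at least half of its elements in the union of the others.

Suppose that such an element also lies in $P_\kappa+P_\nu$. We can name these slopes so that $\nu\notin\{\lambda_1,\lambda_2\}$, and then apply $\pi_\nu$. Thus at least $t^2/2$ pairs $(a_1,a_2)\in D_{\lambda_1}\times D_{\lambda_2}$ satisfy an equation
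\begin{equation}\label{eq:linear}
(\lambda_1-\nu)a_1+(\lambda_2-\nu)a_2=(\kappa-\nu)a_3,
\end{equation}
with $\nu\in\Lambda\setminus\{\lambda_1,\lambda_2\}$, $\kappa\in\Lambda\setminus\{\nu\}$ and $a_3\in A_*$.

By~\eqref{eq:cs} and Cauchy--Schwarz, these pairs determine $\gtrsim t^2/\rho$ distinct ratios $s=a_1/a_2$. Choose one solution of~\eqref{eq:linear} for each ratio. Some $\nu$ is used by a set $R$ of ratios with
\begin{equation}\label{eq:R}
|R|\gtrsim\frac{t^2}{\rho N}.
\end{equation}
Fix this $\nu$, and put $\alpha=\lambda_1-\nu$ and $\beta=\lambda_2-\nu$. Both are nonzero. For each $s\in R$ we have $\alpha s+\beta=(\kappa-\nu)a_3/a_2$, where $\kappa,a_2,a_3$ depend on $s$.

\paragraph{Counting incidences.}
Let $Q'=\bigcup_{\kappa\in\Lambda}(\kappa-\nu)Q$, so that $|Q'|\lesssim N|Q|$. For nonzero $w,w'\in\CC$, let $\ell_{w,w'}$ be the line
\[ y=w'(\alpha x/w+\beta). \]
Different pairs $(w,w')$ give different lines. We give $\ell_{w,w'}$ the weight $r_*(w)r_*(w')\le n^2$, and ignore lines of weight zero. The weights sum to at most $n^4$. Their $3/2$-th powers sum to $(\sum_wr_*(w)^{3/2})^2\le n^2E_*$.

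Let $s\in R$. In $A_*$, choose a neighbor $b_1$ of $a_1$, a neighbor $b_3$ of $a_3$, and neighbors $b_2,b_4$ of $a_2$. There are at least $d^4$ choices. With $w=b_2/b_1$ and $w'=b_4/b_3$, we have
\[ ws=\frac{b_2/a_2}{b_1/a_1}\in Q,\qquad w'(\alpha s+\beta)=(\kappa-\nu)\frac{b_4/a_2}{b_3/a_3}\in Q'. \]
This gives a point of $Q\times Q'$ on $\ell_{w,w'}$. The point and the quadruple $(b_1,\dots,b_4)$ together determine $s$, and at most $r_*(w)r_*(w')$ quadruples give the same pair $(w,w')$. Therefore~\eqref{eq:weighted} yields
\[ |R|d^4\lesssim\big(N|Q|^2n^2E_*\big)^{2/3}+Nn^2|Q|^2+n^4. \]
Substituting~\eqref{eq:Q}, \eqref{eq:d}, \eqref{eq:R} and $E_*\ll n^2t$, we find that
\[ \frac{t^2n^8}{\rho NK^4\tau'^4}\lesssim\left(\frac{\rho^2NK^4n^8t}{\tau'^4}\right)^{2/3}+\frac{\rho^2NK^4n^6}{\tau'^4}+n^4. \]

If the first term is the largest, cubing gives $t^4n^8\lesssim\rho^7N^5K^{20}\tau'^4$. By~\eqref{eq:t},
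\[ n^8\lesssim\rho^7N^5K^{20}=(K^3/n)^{369/8}K^{20}. \]
That is, $n^{433}\lesssim K^{1267}$, which is~\eqref{eq:goal}.

If the second term is the largest, then $t^2n^2\lesssim\rho^3N^2K^8$. By~\eqref{eq:t}, $n^4\lesssim\rho^3N^2K^{10}$, and so $K\gtrsim n^{189/551}$.

If the third term is the largest, then $t^2n^4\lesssim\rho NK^4\tau'^4$. Since $\tau'\ll t$ and $\tau'\le n$, we get $n^2\lesssim\rho NK^4$, and so $K\gtrsim n^{71/197}$.

The last two exponents exceed $0.343$, so~\eqref{eq:goal} holds in case (I).

\subsection{The case when $A$ is not concentrated on a plane}\label{sec:nonplanar}

Assume (II). We will estimate the number of quotients $a^{-1}b$ in a plane from above and from below.

\begin{lemma}\label{le:planeupper}
For every plane $\Pi$,
\[ |\{(a,b)\in A^2:a^{-1}b\in\Pi\}|\lesssim Kn+K^4. \]
\end{lemma}

\begin{proof}
Fix a subfield $F$. The planes $H=yF$ partition $\HH^*$, once $0$ is removed from each. Let $n_H=|A\cap H|$, and let $H_0$ maximize $n_H$. We claim that
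\begin{equation}\label{eq:cosets}
\sum_{H\ne H_0}n_H^2\lesssim Kn.
\end{equation}
Identify the right $F$-vector space $\HH$ with $F^2\subset\HH^2$, in such a way that the first coordinate is nonzero on $A$. The sets $A\cap H$ then lie on distinct lines through the origin. If a dyadic range of values of $n_H$ contains at least two planes, then these planes contribute $\lesssim|A+A|$, by Corollary~\ref{co:solymosi}. A single plane $H\ne H_0$ contributes $n_H^2\le n_Hn_{H_0}\le|A+A|$. This proves~\eqref{eq:cosets}.

Suppose that a plane $Fx$ contains $m\ge1$ points of $A$. For elements $a\in A$ in different planes $aF$, the sets $a(A\cap Fx)\subset AA$ are disjoint. So at most $Kn/m$ of the planes $H$ meet $A$. Since $n_{H_0}\le n/2$, Cauchy--Schwarz and~\eqref{eq:cosets} give $n^2\lesssim(Kn/m)Kn$. As $F$ and $x$ were arbitrary, every plane contains $\lesssim K^2$ points of $A$. It follows that $\sum_Hn_H^2\lesssim Kn+K^4$ for every subfield $F$.

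Finally, write $\Pi=Fx=xF'$. Then $a^{-1}b\in\Pi$ means that $b\in aFx=axF'$. The map $H\mapsto Hx$ is a bijection from the planes $yF$ to the planes $yF'$. The required count is $\sum_H|A\cap H||A\cap Hx|$, and Cauchy--Schwarz completes the proof.
\end{proof}

The lower bound comes from the next lemma, which holds for arbitrary sets. Approximate subgroups of unitary groups are known to be close to abelian~\cite{bg12}, but we need explicit exponents. As in the classical proof of Jordan's theorem, we work with elements close to the identity.

\begin{lemma}\label{le:planelower}
Let $X,Y,Z\subset\HH^*$ be finite and nonempty. Let $e$ be the number of pairs $(x,y)\in X\times Y$ with $xy\in Z$. Then some plane contains
\[ \gtrsim\frac{e^6}{|X|^4|Y|^3|Z|^4} \]
points of $Y$.
\end{lemma}

\begin{proof}
By pigeonholing, we may assume that $Y$ lies in a narrow cone. Suppose first that all three sets consist of unit quaternions. Let $m$ be the largest number of points of $Y$ in a plane, and let
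\[ h=\frac{e^2}{2|X||Y||Z|}. \]
We may assume that $h\ge2$, since otherwise the claimed bound is $O(1)$. For $x\in X$ and $z\in Z$, define
\[ Y_{x,z}=\{y\in Y:xy\in Z,\ zy^{-1}\in X\}. \]
For fixed $y$, the numbers of admissible $x$ and of admissible $z$ are equal. So $\sum_{x,z}|Y_{x,z}|\ge e^2/|Y|$ by Cauchy--Schwarz. The pairs $(x,z)$ with $|Y_{x,z}|\ge h$ contribute at least $e^2/(2|Y|)$ to this sum.

Fix such a pair. For $y\in Y_{x,z}$, let $y'$ be a nearest other point of $Y_{x,z}$. By~\eqref{eq:cone}, each point of $\HH$ lies in $O(1)$ of the closed balls with center $y$ and radius $|y-y'|$.

For $W\in\{X,Z\}$, call an ordered pair $(u,u')\in W^2$ {\em close} if at most $C_2|W|/h$ points of $W$ lie within distance $|u-u'|$ of $u$. Here $C_2$ is a large constant. There are at most $C_2|W|^2/h$ close pairs in $W$. The maps $y\mapsto xy$ and $y\mapsto zy^{-1}$ are isometries of the unit sphere. Hence, by the bounded overlap of the balls and Markov's inequality, for at least half of the $y\in Y_{x,z}$ both of the pairs
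\[ (u,u')=(xy,xy')\in Z^2,\qquad(v,v')=(zy^{-1},zy'^{-1})\in X^2 \]
are close. In total, at least $e^2/(4|Y|)$ triples $(x,y,z)$ give two close pairs in this way.

Conversely, fix the two close pairs. The unit quaternion $g=u^{-1}u'=y^{-1}y'$ is not real, because $y'\ne\pm y$. We also have
\[ yg^{-1}y^{-1}=v^{-1}v'. \]
The solutions $y$ of this equation lie in one left coset of the centralizer of $g$, and hence in a plane. Furthermore $y$ determines $x=uy^{-1}$ and $z=vy$. Therefore
\[ \frac{e^2}{|Y|}\ll\frac{|X|^2|Z|^2}{h^2}\,m, \]
which is the required bound.

Now consider general sets. We pass to subsets, reducing $e$ by at most a power of $\log n$. In this way we may assume that each ray from the origin that meets $X$ contains between $\alpha$ and $2\alpha$ of its points. Similarly we may assume this for $Y$ and $Z$, with parameters $\beta$ and $\gamma$.

Project the three sets to the unit sphere. The images have sizes at most $|X|/\alpha$, $|Y|/\beta$ and $|Z|/\gamma$. Each solution of $xy=z$ in the images has at most
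\[ 4\min\{\alpha\beta,\beta\gamma,\alpha\gamma\}\le4(\alpha\beta\gamma)^{2/3} \]
lifts. So, by the case already proved, some plane contains
\[ \gtrsim\beta\cdot\frac{e^6}{(\alpha\beta\gamma)^4}\cdot\frac{\alpha^4\beta^3\gamma^4}{|X|^4|Y|^3|Z|^4}=\frac{e^6}{|X|^4|Y|^3|Z|^4} \]
points of $Y$.
\end{proof}

We return to the set $S$ from Section~\ref{sec:initial}. In case (II), \eqref{eq:level} gives $E(A)\lesssim|S|\tau^2$. By~\eqref{eq:product} and~\eqref{eq:good}, every $\lambda\in S$ satisfies
\[ |AB_\lambda|\gtrsim\frac{n^2}{\rho^{1/2}|S|^{1/2}}. \]
Both $AB_\lambda$ and $AB_\lambda\lambda$ are contained in $AA$. We can therefore apply Lemma~\ref{le:planelower} with $X=Z=AA$, $Y=S$ and $e\gtrsim n^2|S|^{1/2}\rho^{-1/2}$. It gives a plane $\Pi$ with
\[ |S\cap\Pi|\gtrsim\frac{n^4}{\rho^3K^8}. \]
Each element of $S$ has at least $\tau\gtrsim n/K$ representations $a^{-1}b$ with $a,b\in A$. Comparing with Lemma~\ref{le:planeupper}, we get
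\[ \frac{n^5}{\rho^3K^9}\lesssim Kn+K^4. \]
Since $\rho^3=(K^3/n)^{141/8}$, either $K\gtrsim n^{173/503}$ or $K\gtrsim n^{181/527}$. Both exponents exceed $0.343$. This proves~\eqref{eq:goal} in case (II), and completes the proof of Theorem~\ref{th:main}.

\begin{thebibliography}{99}

\bibitem{bw17}
A.~Balog and T.~D. Wooley.
\newblock A low-energy decomposition theorem.
\newblock {\em Quarterly Journal of Mathematics}, 68(1):207--226, 2017.

\bibitem{bl19}
A.~Basit and B.~Lund.
\newblock An improved sum-product bound for quaternions.
\newblock arXiv:1809.02214, 2018.

\bibitem{bloom25}
T.~F. Bloom.
\newblock Control and its applications in additive combinatorics.
\newblock arXiv:2501.09470, 2025.

\bibitem{bssz26}
T.~F. Bloom, W.~Sawin, C.~Schildkraut, and D.~Zhelezov.
\newblock The sum-product conjecture is false for real numbers.
\newblock arXiv:2605.28781, 2026.

\bibitem{bg12}
E.~Breuillard and B.~Green.
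\newblock Approximate groups III: the unitary case.
\newblock {\em Turkish Journal of Mathematics}, 36(2):199--215, 2012.

\bibitem{cushman25}
A.~Cushman.
\newblock A note on the sum-product problem and the convex sumset problem.
\newblock arXiv:2512.13849, 2025.

\bibitem{elekes97}
G.~Elekes.
\newblock On the number of sums and products.
\newblock {\em Acta Arithmetica}, 81(4):365--367, 1997.

\bibitem{er03}
G.~Elekes and I.~Ruzsa.
\newblock Few sums, many products.
\newblock {\em Studia Scientiarum Mathematicarum Hungarica}, 40(3):301--308, 2003.

\bibitem{es83}
P.~Erd{\H{o}}s and E.~Szemer{\'e}di.
\newblock On sums and products of integers.
\newblock In {\em Studies in Pure Mathematics}, pages 213--218, 1983.

\bibitem{gs10}
M.~Z. Garaev and C.-Y. Shen.
\newblock On the size of the set $A(A+1)$.
\newblock {\em Mathematische Zeitschrift}, 265:125--132, 2010.

\bibitem{ggmt25}
W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao.
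\newblock On a conjecture of Marton.
\newblock {\em Annals of Mathematics}, 201(2):515--549, 2025.

\bibitem{kk10}
N.~H. Katz and P.~Koester.
\newblock On additive doubling and energy.
\newblock {\em SIAM Journal on Discrete Mathematics}, 24(4):1684--1693, 2010.

\bibitem{kr13}
S.~Konyagin and M.~Rudnev.
\newblock On new sum-product-type estimates.
\newblock {\em SIAM Journal on Discrete Mathematics}, 27(2):973--990, 2013.

\bibitem{ks15}
S.~Konyagin and I.~Shkredov.
\newblock On sum sets of sets having small product set.
\newblock {\em Proceedings of the Steklov Institute of Mathematics}, 290(1):288--299, 2015.

\bibitem{ks16}
S.~Konyagin and I.~Shkredov.
\newblock New results on sums and products in $\RR$.
\newblock {\em Proceedings of the Steklov Institute of Mathematics}, 294(1):78--88, 2016.

\bibitem{rs22}
M.~Rudnev and S.~Stevens.
\newblock An update on the sum-product problem.
\newblock {\em Mathematical Proceedings of the Cambridge Philosophical Society}, 173(2):411--430, 2022.

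\bibitem{shakan19}
G.~Shakan.
\newblock On higher energy decompositions and the sum-product phenomenon.
\newblock {\em Mathematical Proceedings of the Cambridge Philosophical Society}, 167(3):599--617, 2019.

\bibitem{shkredov16}
I.~Shkredov.
\newblock Difference sets are not multiplicatively closed.
\newblock {\em Discrete Analysis}, Paper 17, 2016.

\bibitem{solymosi09}
J.~Solymosi.
\newblock Bounding multiplicative energy by the sumset.
\newblock {\em Advances in Mathematics}, 222(2):402--408, 2009.

\bibitem{st12}
J.~Solymosi and T.~Tao.
\newblock An incidence theorem in higher dimensions.
\newblock {\em Discrete \& Computational Geometry}, 48(2):255--280, 2012.

\bibitem{sw17}
J.~Solymosi and C.~Wong.
\newblock An application of kissing numbers in sum-product estimates.
\newblock arXiv:1709.08758, 2017.

\bibitem{zwz26}
K.~Zhang, Y.~Wang, and Y.~Zeng.
\newblock A refined sum-product estimate via higher energies.
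\newblock arXiv:2609.25711, 2026.

\bibitem{zzw26}
K.~Zhang, Y.~Zeng, and Y.~Wang.
\newblock Ideal-smooth sets and an explicit upper bound for the real sum-product exponent.
\newblock arXiv:2610.05725, 2026.

\end{thebibliography}

\end{document}
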